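# Uniqueness and symmetry of large solutions: the conjectures of McKenna and Brezis

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\Delta u=f(u)$ has at most one solution blowing up on the boundary of a bounded Lipschitz domain whenever $f(t)+\lambda_1t$ is nondecreasing. This settles a conjecture of McKenna. The result holds for elliptic operators with Lipschitz coefficients, and we show that it fails for Hölder coefficients. We also prove Brezis's conjecture: if $f$ is locally Lipschitz and nonnegative near $+\infty$, every large solution in a ball is radial. As an application, we obtain uniqueness for $-\Delta z+g(z)|\nabla z|^2=a(x)$ with $a$ positive and Lipschitz, and with an arbitrary singularity of $g\ge0$ at zero.

## 1. Introduction

Let $\Omega\subset\mathbb R^N$, $N\ge2$, be a bounded domain. A *large solution* of $\Delta u=f(u)$ is a solution that tends to $+\infty$ at $\partial\Omega$. The standard hypotheses, going back to Keller and Osserman [Ke, Os], are that for some $t_*$
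$$
f(t_*)>0,\qquad f\ge0\ \text{ on }[t_*,\infty),\qquad \int^\infty\Big(\int_{t_*}^t f\Big)^{-1/2}dt<\infty. \tag{KO}
$$

Our starting point is the work of Arcoya, Carmona, Leonori, Martínez-Aparicio, Orsina and Petitta [A] on
$$
-\Delta z+g(z)|\nabla z|^2=a(x)\ \text{ in }\Omega,\qquad z=0\ \text{ on }\partial\Omega, \tag{1.1}
$$
with $g\ge0$ singular at zero. They prove existence by a change of variable that leads to a Keller–Osserman estimate. For strong singularities, (1.1) is equivalent to the large solution problem for $\Delta u=a(x)f(u)$, and $g\geq 0$ means exactly that $f$ is nondecreasing. Uniqueness for (1.1) thus leads to the first of two basic conjectures on large solutions. We state both as formulated by Costin and Dupaigne [CD, Conjectures 1.3 and 1.6].

**McKenna's conjecture.** If $\Omega$ is smooth, $f\in C^1(\mathbb R)$ satisfies (KO), and $f(t)+\lambda_1t$ is increasing, then there is exactly one large solution. Here $\lambda_1$ is the first Dirichlet eigenvalue.

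**Brezis's conjecture.** If $\Omega$ is a ball and $f\in C^1(\mathbb R)$ satisfies (KO), then every large solution is radial.

### Previous results

McKenna's conjecture was proved for balls in [CD]. In other domains, uniqueness has required additional structure on $f$. It is known:

- under convexity or superadditivity-type conditions, by Marcus–Véron [MV] and López-Gómez–Maire–Véron [LMV];
- in mean-convex domains when $\sqrt F$ is eventually convex, where $F'=f$, by Costin–Dupaigne–Goubet [CDG];
- in convex or $C^{1,1}$ domains under related convexity and growth conditions, by Kim [Ki].

Kim (August 2026) records that uniqueness for general nondecreasing $f$ is open even in an ellipsoid.

Brezis's conjecture is known under each of the following additional hypotheses:

- $f'/\sqrt F\to\infty$, by McKenna–Reichel–Walter [MRW];
- $f$ is eventually convex, by Porretta–Véron [PV];
- $f(t)+Kt$ is nondecreasing, by Costin–Dupaigne [CD];
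- $f(t)+Kt^p$ is eventually nondecreasing and a further asymptotic condition holds, by Cortázar–Elgueta–García-Melián [CEG].

Uniqueness results for (1.1) include [AS], for integrable singularities, and [CL], for $g(s)=k/s$.

### New results

Let $\mathcal L=A_{ij}(x)\partial_{ij}+b_i(x)\partial_i$ be uniformly elliptic, with $A$ symmetric and $A,b$ Lipschitz on $\overline\Omega$. Solutions of $\mathcal Lu=f(u)$ are taken in $W^{2,N}_{\rm loc}$.

For Lipschitz $\Omega$, let $h\in C(\overline\Omega)$ be the positive solution of $\mathcal Lh=-1$ with $h=0$ on $\partial\Omega$ [GT, Theorem 9.30]. Let $\lambda_1>0$ be the principal Dirichlet eigenvalue of $-\mathcal L$, and $\varphi>0$ its eigenfunction [BNV].

**Theorem A (uniqueness).** *Let $\Omega$ be a bounded Lipschitz domain and $f\in C(\mathbb R)$.*

1. *If $f(t)+Kt$ is nondecreasing for large $t$, for some $K$, then for any two large solutions of $\mathcal Lu=f(u)$ there is $C$ with $|u_1-u_2|\le Ch$. In particular, $u_1-u_2\to0$ at $\partial\Omega$.*
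2. *If $f(t)+\lambda_1t$ is nondecreasing on $\mathbb R$, there is at most one large solution.*

**Theorem B (symmetry).** *Let $f$ be locally Lipschitz and nonnegative near $+\infty$. Every large solution of $\Delta u=f(u)$ in the unit ball is radial, and $\partial_ru>0$ for $0<r<1$.*

These theorems prove the two conjectures. The easy existence part of McKenna's statement is recalled in Remark 3.4.

Theorem A covers $\Delta u=a(x)f(u)$ when $a$ is Lipschitz and positive on $\overline\Omega$. This regularity is sharp in the Hölder scale.

**Theorem C (sharpness).** *Let $\Omega$ be any smooth bounded domain and $0<\alpha<1$. There are a positive $a\in C^{0,\alpha}(\overline\Omega)$ and a smooth $f$ satisfying (KO), with $f,f'>0$, such that $\Delta u=a(x)f(u)$ has two distinct large solutions. One can even take $a\in\bigcap_{\alpha<1}C^{0,\alpha}(\overline\Omega)$.*

By a *solution* of (1.1) we mean a distributional solution $z\in H^1_0(\Omega)$ that is locally bounded away from zero and has $g(z)|\nabla z|^2\in L^1(\Omega)$. The solutions constructed in [A, Theorem 1.1] are of this kind, by [A, Proposition 2.3].

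**Corollary D.**

1. *Let $\Omega$ be Lipschitz, let $a$ be Lipschitz and positive on $\overline\Omega$, and let $g:(0,\infty)\to[0,\infty)$ be continuous. Then (1.1) has at most one solution.*
2. *Let $\Omega$ be smooth and $1<\gamma<2$. There are a smooth $g>0$, with $g(s)\asymp s^{-\gamma}$ near $0$, and a positive $a\in C^{0,2-2/\gamma}(\overline\Omega)$, for which (1.1) has two solutions.*

We do not treat uniqueness in domains rougher than Lipschitz, or symmetry when $f$ takes negative values arbitrarily far out.

The main new tool for Theorem A is Lemma 2.1. It gives stability of solutions with boundary value $n$ under perturbation of the coefficients, uniformly in $n$. For Theorem B we control $\nabla u$ only on a sequence of level sets, chosen by a maximal function argument. This suffices to move planes.

Throughout, $c$ and $C$ denote positive constants that may change from line to line.

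## 2. A differential inequality

Fix $\Lambda,K\ge1$. Let $\mathcal E(\Lambda)$ be the class of operators $\mathcal L$ on $\mathbb R^N$ for which $A\ge\Lambda^{-1}I$ and the sup norms and Lipschitz constants of $A,b$ are at most $\Lambda$. Matrices carry the Frobenius norm. This class is convex and closed under mollification.

Fix also positive numbers $(\delta_j)_{j\ge j_0}$ with $\sum\delta_j<\infty$. We consider nonlinearities such that
$$
f(t)+Kt\ \text{ is nondecreasing on }\mathbb R,\qquad f(t)\ge 2^j\delta_j^{-2}\ \text{ for }t\ge2^j,\ j\ge j_0. \tag{2.1}
$$
The summability of $\delta_j$ is a dyadic form of the Keller–Osserman condition.

**Lemma 2.1.** *For every $\eta>0$ there is $C_\eta$, depending only on $\eta,N,\Lambda,K,(\delta_j)$, with the following property. Let $\mathcal L\in\mathcal E(\Lambda)$ and $f$ be smooth, with $f$ satisfying (2.1). Let $u\ge1$ be a bounded smooth solution of $\mathcal Lu=f(u)$ in an open set, and put $L=\mathcal L-f'(u)$. Then there is a $C^2$ function $\Phi$ on that set such that*
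$$
0\le\Phi\le\eta|\nabla u|,\qquad L\Phi\ge|D^2u|+|\nabla u|-C_\eta .
$$

*Proof.* As in Bernstein's method, we use convex functions of the gradient. Write
$$
p=|\nabla u|,\qquad S=|D^2u|,\qquad Q=p^2/u,\qquad E=S+Q .
$$
The equation and its first derivatives give
$$
|f(u)|\le\Lambda(S+p),\qquad |L\nabla u|\le C(S+p). \tag{2.2}
$$

*Step 1: one building block.* Let $\psi(r)=(\sqrt{1+r}-1)^2$ and $\Psi(\xi)=\psi(|\xi|)$. Then $0\le\psi'\le1$ and $\psi''=\frac12(1+r)^{-3/2}$. Hence $\Psi\in C^2(\mathbb R^N)$ and $D^2\Psi(\xi)\ge\psi''(|\xi|)I$.

Put $\psi^*(r)=r\psi'-\psi=\int_0^rs\psi''(s)\,ds$. Since $\psi''$ decreases and $r^{3/2}\psi''$ increases,
$$
\tfrac12r^2\psi''\le\psi^*\le2r^2\psi'',\qquad\text{and also}\quad \psi^*\le r. \tag{2.3}
$$

Let $\kappa=1/(80\Lambda^4)$, and let $m$ be any positive constant multiple of $u^\kappa$. Set $\xi=\nabla u/m$ and $\Phi_m=m\Psi(\xi)$, so that $0\le\Phi_m\le p$. Below, $\psi''$ and $\psi^*$ are evaluated at $p/m$. We have
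$$
\Phi_m=\Psi_k\,\partial_ku-\psi^*m,\qquad \partial_i\Phi_m=\Psi_k\,\partial_{ik}u-\psi^*\partial_im .
$$
One more differentiation gives
$$
L\Phi_m=mA_{ij}\Psi_{kl}\,\partial_i\xi_k\,\partial_j\xi_l+\Psi_k\,L\partial_ku-\psi^*Lm. \tag{2.4}
$$

Since $mD\xi=D^2u-\kappa\,\nabla u\otimes\nabla u/u$, the first term is at least
$$
\frac{\psi''}{\Lambda m}\Big(\frac{S^2}2-\kappa^2Q^2\Big).
$$
The second term is at least $-C(S+p)$. For the third, (2.2), $f'\ge-K$ and Young's inequality give
$$
-\frac{Lm}m=f'(u)+\kappa(1-\kappa)\frac{A\nabla u\cdot\nabla u}{u^2}-\kappa\frac{f(u)}u
\ge\frac{\kappa}{4\Lambda}\frac{p^2}{u^2}-\kappa\Lambda\frac Su-C .
$$
By (2.3), it follows that
$$
-\psi^*Lm\ge\frac{\psi''}m\Big(\frac\kappa{8\Lambda}Q^2-2\kappa\Lambda SQ\Big)-Cp .
$$
Now $2\kappa\Lambda SQ\le S^2/(4\Lambda)+4\kappa^2\Lambda^3Q^2$, and $5\kappa^2\Lambda^3=\kappa/(16\Lambda)$. Adding the three terms, we obtain
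$$
L\Phi_m\ge \frac{c\,E^2}{m(1+p/m)^{3/2}}-C(S+p), \tag{2.5}
$$
with $c,C$ depending only on $N,\Lambda,K$.

*Step 2: summation.* Put $P_j=2^j/\delta_j$ and $m_j=P_j(u/2^j)^\kappa$. Let $J$ be large, and let $J'\ge J$ satisfy $2^{J'}>\sup u$. Set
$$
\widetilde\Phi=\sum_{j=J}^{J'}\delta_j\Phi_{m_j},\qquad \sigma_J=\sum_{j\ge J}\delta_j .
$$
Then $0\le\widetilde\Phi\le\sigma_Jp$. For each $j\in[J,J']$, (2.5) gives
$$
L\widetilde\Phi\ge \frac{c\,\delta_jE^2}{m_j(1+p/m_j)^{3/2}}-C\sigma_J(S+p). \tag{2.6}
$$

At a point where $u\ge2^J$, choose $j$ with $2^j\le u<2^{j+1}$, and put $y=p/P_j$. Then $P_j\le m_j\le2P_j$. By (2.1) and (2.2),
$$
\delta_jS\ge P_j(\Lambda^{-1}-\delta_jy),\qquad \delta_jQ\ge P_jy^2/2 .
$$
For large $J$ this yields $\delta_jE\ge cP_j(1+y)^2$, and in particular $E\ge p$. The first term in (2.6) is therefore at least $cE\ge 2c_1(S+p)$, with $c_1>0$ independent of $J$. Fix $J$ so large that also $C\sigma_J\le c_1$ and $\sigma_J\le c_1\eta$. Then $L\widetilde\Phi\ge c_1(S+p)$ at this point.

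At a point where $1\le u<2^J$, use $j=J$. Here $m_J$ lies between positive constants depending on $J$, and $p^2\le2^JE$. So the first term in (2.6) is at least $c_JE^2(1+E)^{-3/4}$, while $S+p\le C_J(1+E)$. The former is superlinear in $E$, hence $L\widetilde\Phi\ge c_1(S+p)-C'_J$.

Thus $\Phi=\widetilde\Phi/c_1$ has the required properties. ∎

## 3. Proof of Theorem A

### Two standard facts

**Lemma 3.1.** *There is $\mu=\mu(N,\Lambda,K,\operatorname{diam}\Omega)>0$ with the following property. Let $G\subset\Omega$ be open with $|G|\le\mu$, and let $\mathcal L\in\mathcal E(\Lambda)$ and $M\ge0$. If $w\in W^{2,N}_{\rm loc}(G)$ satisfies*
$$
\limsup_{x\to\partial G}w\le0,\qquad \mathcal Lw\ge-Kw-M\ \text{ in }\{w>0\},
$$
*then $w\le M$.*

*Proof.* The Alexandrov–Bakelman–Pucci estimate [GT, Theorem 9.1] on $\{w>0\}$ gives $\sup w^+\le C\mu^{1/N}(K\sup w^++M)$. Choose $\mu$ with $C\mu^{1/N}\le1/(2K)$. ∎

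**Lemma 3.2.** *There are $X\in C_c^\infty(\mathbb R^N;\mathbb R^N)$ and $c_0>0$ such that:*

- (a) *$T_\varepsilon=\mathrm{id}-\varepsilon X$ maps $\overline\Omega$ into $\Omega$ for all small $\varepsilon>0$;*
- (b) *every compact subset of $\Omega$ lies in a smooth open set $D\Subset\Omega$ whose outer normal satisfies $X\cdot\nu\ge c_0$.*

We call such sets $D$ *transversal*.

*Proof.* Cover $\partial\Omega$ by finitely many balls $B_i$ such that, in $3B_i$, $\Omega$ is the region below a Lipschitz graph in a unit direction $e_i$. Take $0\le\chi_i\in C_c^\infty(B_i)$ with $\sum\chi_i=1$ near $\partial\Omega$, and put $X=\sum\chi_ie_i$.

For (a), perform the steps $-\varepsilon\chi_i(x)e_i$ successively. Each nonzero step takes place in $2B_i$ and moves a point of $\overline\Omega$ into $\Omega$.

For (b), let $d=\operatorname{dist}(\cdot,\mathbb R^N\setminus\Omega)$. Let $x\in\Omega\cap B_i$ be a point near $\partial\Omega$ where $d$ is differentiable, and let $y$ be its nearest boundary point. For a fixed $c>0$, we have $y+tw\notin\Omega$ whenever $|w-e_i|\le c$ and $t>0$ is small. Thus $(y-x)\cdot w\ge0$ for all these $w$, which gives $-\nabla d(x)\cdot e_i\ge c$. Hence $-X\cdot\nabla d\ge c$ a.e. in $\Omega$ near $\partial\Omega$.

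Let $d_\tau$ be the mollification of $d$ at scale $\tau$, and let $D=\{d_\tau>3\tau\}$. On $\partial D$ we have $2\tau\le d\le4\tau$, $|\nabla d_\tau|\le1$ and $-X\cdot\nabla d_\tau\ge c-C\tau$. Taking $\tau$ small proves (b), with $c_0=c/2$. ∎

### Stability, uniformly in the boundary value

Suppose that $f\ge0$ is continuous, satisfies (2.1), and vanishes on $(-\infty,2]$. Let $\omega\Subset D$ be transversal sets such that $G=D\setminus\overline\omega$ has measure at most $\mu$. For $\mathcal L\in\mathcal E(\Lambda)$ and $n\ge1$, consider
$$
\mathcal Lv=f(v)\ \text{ in }G,\qquad v=1\ \text{ on }\partial\omega,\qquad v=n\ \text{ on }\partial D. \tag{3.1}
$$
Schauder's fixed point theorem, applied with $f(\min\{t,n\})$, and the maximum principle give a solution with $1\le v\le n$. It lies in $W^{2,q}(G)$ for all $q<\infty$, and it is unique by Lemma 3.1. These facts only need $f$ to vanish on $(-\infty,1]$.

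**Proposition 3.3.** *Let $v_0,v_1$ solve (3.1) for $\mathcal L_0,\mathcal L_1\in\mathcal E(\Lambda)$, and let $\rho\ge\|A_1-A_0\|_\infty+\|b_1-b_0\|_\infty$. Then*
$$
v_1(x)\le\max_{\overline B(x,C\rho)}v_0+C\rho\qquad\text{whenever }\overline B(x,C\rho)\subset G .
$$
*The constant $C$ depends only on $N,\Lambda,K,(\delta_j),X,c_0$. In particular, it is independent of $n$ and $D$.*

*Proof.* Mollify the coefficients, and replace $f$ by smooth averages of $f(\cdot+\tau)$ over $0<\tau<1/k$. This preserves $\mathcal E(\Lambda)$, the bound $\rho$, condition (2.1), nonnegativity, and the vanishing on $(-\infty,1]$. For fixed $n$ and $G$, the corresponding solutions converge uniformly to $v_0,v_1$, by $W^{2,q}$ estimates and uniqueness. So we may assume that all data are smooth.

Let $v_s\in C^\infty(\overline G)$ solve (3.1) for $\mathcal L_s=(1-s)\mathcal L_0+s\mathcal L_1$. By Lemma 3.1, the operator $L=\mathcal L_s-f'(v_s)$ with Dirichlet conditions is injective, hence invertible. The implicit function theorem shows that $s\mapsto v_s\in C^{2,1/2}(\overline G)$ is $C^1$. With $p=|\nabla v_s|$ and $S=|D^2v_s|$,
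$$
L\,\partial_sv_s=-(\mathcal L_1-\mathcal L_0)v_s\ge-\rho(S+p),\qquad \partial_sv_s=0\ \text{ on }\partial G .
$$

By (2.2) and the product rule, $L(X\cdot\nabla v_s)\le C_1(S+p)$. Take $\Phi$ from Lemma 2.1 with $\eta=c_0/(C_1+1)$, and set
$$
Z=X\cdot\nabla v_s-(C_1+1)\Phi .
$$
Then
$$
LZ\le-(S+p)+C,\qquad X\cdot\nabla v_s-c_0p\le Z\le Cp .
$$
Since $1\le v_s\le n$, we have $\nabla v_s=p\,\nu_D$ on $\partial D$ and $\nabla v_s=p\,\nu_\omega$ on $\partial\omega$. Transversality gives $\liminf_{x\to\partial G}Z\ge0$.

The function $w=\partial_sv_s-\rho Z$ therefore satisfies $Lw\ge-C\rho$ and $\limsup_{x\to\partial G}w\le0$. Since $f'\ge-K$, Lemma 3.1 gives $w\le C\rho$. Hence
$$
\partial_sv_s\le C_2\rho\,(1+|\nabla v_s|).
$$

Finally, solve $\gamma'=-C_2\rho\,\nabla v_s(\gamma)/\sqrt{1+|\nabla v_s(\gamma)|^2}$ backwards from $\gamma(1)=x$. The curve stays in $\overline B(x,C_2\rho)$, and $\frac d{ds}v_s(\gamma(s))\le2C_2\rho$. Integrating over $[0,1]$ proves the claim. ∎

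### Proof of part 1

Let $u_1,u_2$ be large solutions. We may take $K\ge1$.

*Step 1: reduction to (2.1).* For $t\ge\min u_1$, let $\hat f(t)=1+\max_{[\min u_1,t]}f^+$. We claim that
$$
\int^\infty\big(t\hat f(t)\big)^{-1/2}dt<\infty. \tag{3.2}
$$
Suppose not. For every large $M$, the solution of $\phi'=(1+2\int_M^\phi\hat f)^{1/2}$, $\phi(0)=M$, then exists on $[0,\infty)$ and satisfies $\phi''=\hat f(\phi)$. Choose $\zeta=Ce^{\beta x_1}$ such that $\mathcal L\zeta\ge0$ and $A\nabla\zeta\cdot\nabla\zeta\ge1$ in $\Omega$. Then $\phi(\zeta)$ is a bounded subsolution of $\mathcal Lw=\hat f(w)$, and $u_1$ is a supersolution. Comparison gives $u_1\ge M$ for every large $M$, which is absurd.

Since $\hat f$ is nondecreasing, (3.2) implies that $\delta_j=(2^{j+1}/\hat f(2^j))^{1/2}$ is summable. In particular $\hat f(t)/t\to\infty$. The hypothesis on $f$ gives $f(t)\ge\hat f(t)-Kt-C\ge\hat f(t)/2$ for large $t$. So the second condition in (2.1) holds for some $j_0$, and
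$$
f(t)/t\to\infty. \tag{3.3}
$$

Fix a large $t_1$. Redefine $f$ to be $0$ on $(-\infty,2]$ and affine on $[2,t_1]$, leaving it unchanged on $[t_1,\infty)$. After increasing $j_0$, the new $f$ satisfies the assumptions of Proposition 3.3. Each $u_i$ solves the new equation where $u_i>t_1$.

*Step 2: moving one solution inwards.* Extend the coefficients of $\mathcal L$ to $\mathbb R^N$, keeping them bounded, Lipschitz and uniformly elliptic. For small $\varepsilon$, the map $T=T_\varepsilon$ is a diffeomorphism of $\mathbb R^N$. Let $\mathcal L^\varepsilon$ have coefficients
$$
A^\varepsilon=(DT\,A\,DT^{\top})\circ T^{-1},\qquad b^\varepsilon=(\mathcal LT)\circ T^{-1}.
$$
Then $\mathcal L^\varepsilon(w\circ T^{-1})=(\mathcal Lw)\circ T^{-1}$. For a fixed $\Lambda$, the operators $\mathcal L$ and $\mathcal L^\varepsilon$ lie in $\mathcal E(\Lambda)$, and their coefficients differ by at most $C\varepsilon$.

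Fix a transversal set $\omega$ so large that $|\Omega\setminus\omega|\le\mu$, and that $h\le1/K$ and $u_1,u_2>t_1$ on $\Omega\setminus\omega$. For small $\varepsilon$ we have $\overline\omega\subset T(\Omega)$, and $u_2\circ T^{-1}>t_1$ on $T(\Omega)\setminus\omega$.

Choose a transversal set $D\supset T(\overline\Omega)$, and put $n=\max_{\overline D}u_1$. Let $v$ and $v^\varepsilon$ solve (3.1) for $\mathcal L$ and $\mathcal L^\varepsilon$ respectively.

*Step 3: comparison.* The function $u_2\circ T^{-1}$ blows up on $\partial T(\Omega)$. So Lemma 3.1 gives
$$
v^\varepsilon\le u_2\circ T^{-1}\quad\text{in }T(\Omega)\setminus\overline\omega .
$$
Next, let $M=\max_{\partial\omega}u_1/h$ and $w=u_1-v-Mh$. Then $w\le0$ on $\partial G$. Where $w>0$,
$$
\mathcal Lw\ge-K(u_1-v)+M=-Kw+M(1-Kh)\ge-Kw .
$$
Hence $u_1\le v+Mh$ in $G$.

Fix $x\in\Omega\setminus\overline\omega$. For small $\varepsilon$, these two comparisons and Proposition 3.3 give
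$$
u_1(x)\le Mh(x)+\max_{\overline B(x,C\varepsilon)}u_2\circ T_\varepsilon^{-1}+C\varepsilon ,
$$
with $M$ and $C$ independent of $\varepsilon$. Letting $\varepsilon\to0$ gives $u_1-u_2\le Mh$ outside $\overline\omega$. Exchanging $u_1$ and $u_2$, and using $\min_{\overline\omega}h>0$, proves part 1. ∎

### Proof of part 2

We return to the original $f$ and take $K=\max\{1,\lambda_1\}$. Put $\tilde f(t)=f(t)+\lambda_1t$ and $w=u_1-u_2$. By part 1, $w\to0$ at $\partial\Omega$. Moreover,
$$
(\mathcal L+\lambda_1)w=\tilde f(u_1)-\tilde f(u_2)\ge0\quad\text{where }w>0 .
$$
Choose $\omega\Subset\Omega$ with $|\Omega\setminus\omega|\le\mu$, and let $\tau=\max_{\overline\omega}w^+/\varphi$. Lemma 3.1 gives $w\le\tau\varphi$ in all of $\Omega$.

Suppose $\tau>0$. The set $\{w=\tau\varphi\}$ is nonempty and relatively closed. It is open by the strong maximum principle. Hence $w=\tau\varphi$, so $u_1>u_2$ and $\tilde f(u_1)=\tilde f(u_2)$ everywhere. By monotonicity, $\tilde f$ is locally constant on the range of $(u_1+u_2)/2$. This range is a half-line, which contradicts (3.3).

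So $\tau=0$ and $u_1\le u_2$. By symmetry, $u_1=u_2$. ∎

**Remark 3.4 (existence).** Under McKenna's hypotheses, $w=c|x|^2+e^{-k\varphi}-C\varphi$ satisfies
$$
(\Delta+\lambda_1)w\ge2Nc+k^2e^{-k\varphi}|\nabla\varphi|^2 .
$$
First take $2Nc\ge|\tilde f(0)|$. Using Hopf's lemma, take $k$ so that the right side exceeds $\tilde f(1+c\max_{\overline\Omega}|x|^2)$ near $\partial\Omega$. Then take $C$ so that $w\le0$ elsewhere. This makes $w$ a subsolution.

Large constants $n$ are supersolutions, and the minimal solutions above $w$ with boundary value $n$ increase with $n$. By (KO), $f\ge\tilde f/2$ for large $t$, so Keller's estimate [Ke] bounds these solutions locally. Their limit is a large solution.

## 4. Proof of Theorem B

Let $f\ge0$ on $[t_*,\infty)$, and put $F(t)=1+\int_{t_*}^tf$. We use the radial coordinate
$$
s(x)=-\int_{|x|}^1r^{1-N}dr .
$$
In this coordinate the radial part of the Laplacian is $J(s)^{-1}\partial_s^2$, where $J=|x|^{2N-2}$ is smooth and increasing in $s$.

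### Level sets lie in thin shells

The next lemma is a variant of [CD, Theorem 1.1]. We prove the form that we need.

**Lemma 4.1.** *We have $F(t)\to\infty$. There is a function $\ell(t)=o(1/F(t))$ such that, whenever $t=u(x)\le t'=u(x')$ and $t$ is large,*
$$
c\int_t^{t'}F^{-1/2}-\ell(t')\le s(x')-s(x)\le C\int_t^{t'}F^{-1/2}+\ell(t'). \tag{4.1}
$$

*Proof.* Let $\overline u(s)$ and $\underline u(s)$ be the maximum and minimum of $u$ on the sphere with coordinate $s$. They are locally semiconvex and locally semiconcave, respectively. The sign of the spherical Laplacian at an extremum gives
$$
\overline u''\ge Jf(\overline u),\qquad \underline u''\le Jf(\underline u)\qquad\text{a.e.}
$$
Choose $s_0<0$ such that $\underline u>t_*$ on $[s_0,0)$. On this interval $\overline u$ is convex and tends to infinity. After increasing $s_0$, we may assume $\overline u'(s_0+)>0$. Put $t_0=\overline u(s_0)$ and $m_0=\min_{[s_0,0)}\underline u$, and define
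$$
\alpha(t)=\overline u^{-1}(t)\quad(t\ge t_0),\qquad \beta(t)=\max\{s:\underline u(s)\le t\}\quad(t\ge m_0).
$$
Let $\ell=\beta-\alpha\ge0$. For large $t$, the set $\{u=t\}$ lies in $\{\alpha(t)\le s\le\beta(t)\}$. Set
$$
\mathcal A(t)=\overline u'(s_0+)^2+2\int_{t_0}^tJ(\alpha)f,\qquad
\mathcal B(t)=1+\underline u'(s_0+)^2+2\int_{m_0}^tJ(\beta)f .
$$
Both are comparable to $F$ on $[t_0,\infty)$.

Multiplying the inequality for $\overline u$ by $\overline u'$ and integrating gives $\overline u'\ge\mathcal A(\overline u)^{1/2}$.

We also have $\underline u'\le\mathcal B(\underline u)^{1/2}$ a.e. Indeed, $s\le\beta(\underline u(s))$, so $(\underline u')^2-\mathcal B(\underline u)$ is nonincreasing on each maximal interval where $\underline u'>0$. Since $\underline u'$ has only downward jumps, such an interval starts either at $s_0$ or at a point where the right derivative is zero. In both cases the initial value is negative.

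Since $\underline u(\beta(t))=t$, these bounds give, for $t\le t'$,
$$
\alpha(t')-\alpha(t)\le\int_t^{t'}\mathcal A^{-1/2},\qquad \beta(t')-\beta(t)\ge\int_t^{t'}\mathcal B^{-1/2}. \tag{4.2}
$$
This proves (4.1). It also proves $\int^\infty F^{-1/2}<\infty$, so $F\to\infty$.

It remains to estimate $\ell$. Put
$$
Y(t)=1+\int_{t_0}^t\ell f,\qquad Z(t)=\int_t^\infty YF^{-3/2},\qquad I(t)=\int_t^\infty F^{-3/2}.
$$
Since $Y\le CF$, the function $Z$ is finite. Since $J$ is Lipschitz, $\mathcal B-\mathcal A\le CY$. Letting $t'\to\infty$ in (4.2) gives
$$
\ell(t)\le\int_t^\infty\big(\mathcal A^{-1/2}-\mathcal B^{-1/2}\big)\le\frac12\int_t^\infty(\mathcal B-\mathcal A)\mathcal A^{-3/2}\le CZ(t).
$$
As $Z$ decreases, $Y(\tau)\le Y(t)+CZ(t)F(\tau)$ for $\tau\ge t$. Hence
$$
Z(t)\le Y(t)I(t)+CZ(t)\int_t^\infty F^{-1/2}.
$$
For large $t$ we conclude that $\ell\le CYI$, and so $Y'\le CYIf$. By Fubini's theorem, $\int_{t_0}^\infty If\le\int_{t_0}^\infty F^{-1/2}<\infty$. Gronwall's lemma shows that $Y$ is bounded. Finally,
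$$
\ell(t)\le CI(t)\le \frac C{F(t)}\int_t^\infty F^{-1/2}=o(1/F(t)).\qquad∎
$$

### Convergence of the gradient at one point

**Lemma 4.2.** *Let $v_k\in C^2(\overline{B_R})$ satisfy $|v_k|\le1$, $v_k(0)=0$ and $\Delta v_k=G_k'(v_k)\ge0$. Assume that each $G_k'$ is Lipschitz, and that $|G_k(\tau)|\le\epsilon_k|\tau|$ on $[-1,1]$ with $\epsilon_k\to0$. Then:*

- (a) *the $v_k$ are uniformly Lipschitz on $B_{R/2}$;*
- (b) *if $v_k\to V(e\cdot y)$ uniformly on $B_{R/2}$, with $|e|=1$ and $V$ strictly increasing, then $\nabla v_k(0)\to\vartheta e$ for some $\vartheta>0$.*

No uniform bound on $G_k'$ is assumed.

*Proof.* By scaling, take $R=4$. We often drop the index $k$, and we write $g=G'(v)$, $W=G(v)$ and $p=|\nabla v|$.

(a) We use Modica's function $P=p^2/2-W$ [Mo]. It satisfies
$$
\nabla P=D^2v\,\nabla v-g\nabla v,\qquad \Delta P=|D^2v|^2-g^2 .
$$
The last expression is locally Hölder continuous, so $P\in C^2$. Where $p>0$, the inequality $|D^2v|\,p\ge|\nabla P+g\nabla v|$ gives
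$$
\Delta P\ge2g\,\nabla v\cdot\nabla P/p^2 .
$$
Let $\zeta=16-|y|^2$ and $\gamma(v)=\frac14\log(2+v)$. At a positive maximum of $\zeta^2Pe^{-\gamma(v)}$,
$$
\nabla\log P=\gamma'\nabla v-2\nabla\zeta/\zeta,\qquad \Delta\log P\le\gamma'g+\gamma''p^2+C/\zeta^2 .
$$
If $p>0$ there, combining these relations yields
$$
g\Big(\gamma'-\frac C{\zeta p}\Big)+\big(-\gamma''-2(\gamma')^2\big)p^2\le\frac C{\zeta^2}.
$$
Here $g\ge0$, $\gamma'\ge1/12$ and $-\gamma''-2(\gamma')^2\ge1/72$. Thus $\zeta p\le C$ at the maximum. Since $W$ is uniformly bounded, (a) follows.

(b) *Step 1: the limit is linear.* The measures $\Delta v_k\ge0$ have uniformly bounded mass on compact sets, because $|v_k|\le1$. Integration by parts gives, for $0\le\chi\in C_c^\infty(B_2)$,
$$
\int\chi|\nabla(v_k-v_l)|^2\le C\|v_k-v_l\|_{L^\infty(B_2)} .
$$
So $v_k$ converges strongly in $H^1_{\rm loc}(B_2)$.

Let $\mathsf T(\xi)=\xi\otimes\xi-\frac12|\xi|^2I$. Then
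$$
\operatorname{div}\mathsf T(\nabla v)=\Delta v\,\nabla v=\nabla W. \tag{4.3}
$$
Since $W\to0$ uniformly, passing to the limit shows that $(V')^2$ is constant. Hence $V(t)=\vartheta t$ with $\vartheta>0$.

*Step 2: decay of the excess.* Let $M\ge2/\vartheta$ be a Lipschitz bound for all $v_k$ on $B_2$. Let $q_r$ be the mean of $\nabla v$ on $B_r$, and let $E(r)$ be the mean of $|\nabla v-q_r|^2$ on $B_r$. We claim that there are $\theta\in(0,1/4)$ and $E_*>0$, depending only on $N$ and $M$, such that for $r\le1$
$$
|q_r|\ge1/M,\quad E(r)\le E_*\quad\Longrightarrow\quad E(\theta r)\le\tfrac14E(r)+\sup_{B_r}|W| . \tag{4.4}
$$

The proof uses only the Lipschitz bound, subharmonicity and (4.3). These are preserved on replacing $v,W$ by $v(ry)/r$, $W(ry)$, so we take $r=1$. Write $q=q_1$, $E=E(1)$ and $w=v-q\cdot y$. By (4.3),
$$
q\,\Delta v=\nabla W-\operatorname{div}\mathsf T(\nabla w).
$$
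Testing with $q$ times a cutoff function gives
$$
\int_{B_{1/2}}\Delta v\le C\big(E+\sup_{B_1}|W|\big).
$$
Morrey's inequality and $|\nabla w|\le2M$ give $\operatorname{osc}_{B_1}w\le C\|\nabla w\|_{L^{2N}(B_1)}\le CE^{1/(2N)}$.

Let $H$ be the harmonic function in $B_{1/2}$ that equals $w$ on the boundary. Then
$$
\int_{B_{1/2}}|\nabla(w-H)|^2=\int_{B_{1/2}}(H-w)\Delta v\le CE^{1/(2N)}\big(E+\sup_{B_1}|W|\big).
$$
Since $\int_{B_{1/2}}|\nabla H|^2\le CE$, interior estimates for $H$ yield
$$
E(\theta)\le C\theta^2E+C\theta^{-N}E^{1/(2N)}\big(E+\sup_{B_1}|W|\big).
$$
Choosing $\theta$ and then $E_*$ small proves (4.4).

*Step 3: iteration.* By Step 1, $q_1\to\vartheta e$ and $\sigma_k:=E(1)+M\epsilon_k\to0$ as $k\to\infty$. Since $v(0)=0$, we have $\sup_{B_r}|W|\le\sigma_kr$. For large $k$, induction on $i$ using (4.4) gives
$$
E(\theta^i)\le4\sigma_k2^{-i},\qquad |q_{\theta^{i+1}}-q_{\theta^i}|\le\theta^{-N/2}E(\theta^i)^{1/2}.
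$$
The increments sum to at most $C\sqrt{\sigma_k}$, so the hypotheses of (4.4) persist at every step. Letting $i\to\infty$ gives $|\nabla v_k(0)-q_1|\le C\sqrt{\sigma_k}\to0$. ∎

### Good levels

**Lemma 4.3.** *There are $t_k\to\infty$ such that $\nabla u\ne0$ on $\{u=t_k\}$ and*
$$
\sup_{\{u=t_k\}}\Big|\frac{\nabla u(x)}{|\nabla u(x)|}-x\Big|\longrightarrow0 .
$$

*Proof.* The function $\phi=F^{-1/2}$ decreases to $0$, so $\int_{k-1}^\infty|\phi'|=\phi(k-1)$. By the weak-type Hardy–Littlewood maximal inequality, there is $t_k\in[k,k+1]$ such that
$$
|\phi(t_k+\tau)-\phi(t_k)|\le C\phi(k-1)|\tau|\qquad\text{for }|\tau|\le1 .
$$
Put $F_k=F(t_k)$ and
$$
G_k(\tau)=\frac{F(t_k+\tau F_k^{-1/2})}{F_k}-1=\Big(\frac{\phi(t_k)}{\phi(t_k+\tau\phi(t_k))}\Big)^2-1 .
$$
Then $|G_k(\tau)|\le\epsilon_k|\tau|$ on $[-1,1]$, with $\epsilon_k\to0$.

Take any points $x_k\in\{u=t_k\}$, along any subsequence, with $x_k\to e\in\partial B_1$. Define
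$$
v_k(y)=F_k^{1/2}\big(u(x_k+y/F_k)-t_k\big).
$$
Then $v_k(0)=0$ and $\Delta v_k=G_k'(v_k)$. Also $F_k\big(s(x_k+y/F_k)-s(x_k)\big)\to e\cdot y$ locally uniformly. Multiplying (4.1) by $F_k$ gives
$$
c\big(v_k(y')-v_k(y)\big)-o(1)\le e\cdot(y'-y)\le C\big(v_k(y')-v_k(y)\big)+o(1), \tag{4.5}
$$
uniformly for bounded $y,y'$ with $-1\le v_k(y)\le v_k(y')\le1$.

In particular, $|v_k(y)|=1$ forces $|y|\ge c-o(1)$. Since $v_k$ blows up on the boundary of its domain, there is $R>0$ such that, for large $k$, $v_k$ is defined and $|v_k|<1$ on $\overline{B_R}$.

By Lemma 4.2(a), a further subsequence converges uniformly on $B_{R/2}$. By (4.5), the limit is a strictly increasing function of $e\cdot y$. Lemma 4.2(b) gives $F_k^{-1/2}\nabla u(x_k)\to\vartheta e$ with $\vartheta>0$. Since the points $x_k$ were arbitrary, the lemma follows after discarding finitely many $k$. ∎

### Moving planes

Fix $\lambda_0\in(0,1)$. Write $x^\lambda=(2\lambda-x_1,x_2,\dots,x_N)$ and $\Omega_k=\{u<t_k\}\Subset B_1$. For large $k$, the set $\Omega_k$ contains $\{|x|^2\le1-\lambda_0^2\}$, and Lemma 4.3 gives $\partial_1u>0$ on $\{u=t_k,\ x_1\ge\lambda_0/2\}$. We claim that
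$$
x\in\overline{\Omega_k},\quad x_1>\lambda\ge\lambda_0\quad\Longrightarrow\quad x^\lambda\in\Omega_k. \tag{4.6}
$$
If $2\lambda-x_1\ge\lambda_0/2$, then along the segment from $x^\lambda$ to $x$ the function $u$ has positive derivative wherever it equals $t_k$. As $u(x)\le t_k$, this forces $u(x^\lambda)<t_k$. Otherwise $|x|^2-|x^\lambda|^2=4\lambda(x_1-\lambda)\ge\lambda_0^2$, and again $x^\lambda\in\Omega_k$.

We now follow Berestycki and Nirenberg [BN]. Let $\Sigma_\lambda=\Omega_k\cap\{x_1>\lambda\}$ and $w_\lambda(x)=u(x)-u(x^\lambda)$. By (4.6), $w_\lambda\ge0$ on $\partial\Sigma_\lambda$, with strict inequality off the plane $\{x_1=\lambda\}$. Also $\Delta w_\lambda=c_\lambda w_\lambda$, where $|c_\lambda|$ is bounded by the Lipschitz constant of $f$ on $[\min u,t_k]$.

Consider the set of $\lambda\in[\lambda_0,1]$ for which $w_\lambda\ge0$ in $\Sigma_\lambda$. It is closed and contains $1$. If $\lambda$ belongs to it, the strong maximum principle gives $w_\lambda>0$ in each component of $\Sigma_\lambda$. For nearby $\lambda'$, the function $w_{\lambda'}$ is then positive on a compact set whose complement in $\Sigma_{\lambda'}$ has small measure. Lemma 3.1, applied to $-w_{\lambda'}$ on that complement, gives $w_{\lambda'}\ge0$. So the set is also open, and it equals $[\lambda_0,1]$.

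Letting $k\to\infty$ and then $\lambda_0\to0$ gives $u(x)\ge u(x^0)$ for $x_1>0$. The direction $x_1$ was arbitrary, so $u$ is radial. Hopf's lemma for $w_\lambda$ on the plane $\{x_1=\lambda\}$ gives $\partial_ru>0$. ∎

## 5. Proof of Theorem C

We let $f$ oscillate along the blow-up profile and put the weight in resonance with it.

*The nonlinearity.* Let $\sigma(t)=t^{1/\alpha}$. For the last assertion of the theorem, take instead $\sigma(t)=t\log^2t$. In both cases, for large $t$,
$$
\sigma\ge t,\qquad 0<\sigma'\le C\sigma/t,\qquad\int^\infty dt/\sigma<\infty .
$$
Put $\rho(t)=1+\frac12\cos t$, and define $\phi$ by $\phi'(t)=\exp\int_0^t\rho^{-1}$ and $\phi(-\infty)=0$. Then $\phi'/\phi''=\rho$. The ratios $\phi/\phi'$ and $\phi'''/\phi'=(1-\rho')/\rho^2$ are positive and periodic.

Define $f$ near $+\infty$ by
$$
f(\phi(t))=\sigma(t)^2\phi''(t).
$$
Since $\log\phi(t)\asymp t$, we have
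$$
f(s)\asymp s\,\sigma(\log s)^2,\qquad f'(s)\asymp\sigma(\log s)^2. \tag{5.1}
$$
So (KO) holds. Extend $f$ smoothly to $\mathbb R$, with $f,f'>0$ and $f(s)=e^s$ near $-\infty$.

*Two profiles.* Let $\theta_1=0$, $\theta_2=\pi$, and $\mathcal D_iy=2y'+\rho(t+\theta_i)y''$. Set
$$
y_1=\cos t,\qquad y_2=\cos t+z,\qquad z=\tfrac1{16}(\cos2t-\sin2t).
$$
We have $z''+2z'=-\frac12\cos2t$ and $|z''|\le\sqrt2/4$. Therefore
$$
\mathcal D_2y_2-\mathcal D_1y_1=\cos^2t-\tfrac12\cos2t-\tfrac12z''\cos t\ge\tfrac14. \tag{5.2}
$$

Let $d$ be the distance to $\partial\Omega$. Near the boundary, define $t=t(x)$ by $d(x)=\int_t^\infty d\tau/\sigma(\tau)$. Then $|\nabla t|=\sigma(t)$ and $\Delta t=\sigma\sigma'-\sigma\Delta d=O(\sigma^2/t)$. For a constant $k>0$, put
$$
\xi_i(t)=t+\theta_i+\frac{k\,y_i(t)}t,\qquad w_i=\phi(\xi_i(t(x))).
$$
A direct computation gives
$$
\frac{\Delta w_i}{f(w_i)}=\frac{\sigma(t)^2}{\sigma(\xi_i)^2}\Big[(\xi_i')^2+\rho(\xi_i)\xi_i''+\rho(\xi_i)\xi_i'\frac{\Delta t}{\sigma(t)^2}\Big].
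$$
Here $\xi_i'=1+ky_i'/t+O_k(t^{-2})$, $\xi_i''=ky_i''/t+O_k(t^{-2})$ and $\rho(\xi_i)=\rho(t+\theta_i)+O_k(1/t)$. Also $|\xi_i-t|\le4$ for large $t$. So there is $C_0$, independent of $k$, such that
$$
\Big|\frac{\Delta w_i}{f(w_i)}-1-\frac kt\mathcal D_iy_i\Big|\le\frac{C_0}t
$$
for all $t$ beyond a threshold depending on $k$.

*The weight.* Take $k=8C_0$, and near $\partial\Omega$ define
$$
a=1+\frac k{2t}(\mathcal D_1y_1+\mathcal D_2y_2).
$$
Extend $a$ as a smooth positive function in $\Omega$, and set $a=1$ on $\partial\Omega$. By (5.2), in some collar $\{0<d\le d_0\}$,
$$
\Delta w_1\le af(w_1),\qquad \Delta w_2\ge af(w_2).
$$

For points $x,x'$ in the collar with $t\le t'$, put $\tau=\min\{t'-t,1\}$. Then
$$
|a(x)-a(x')|\le C\tau/t,\qquad |x-x'|\ge|d(x)-d(x')|\ge c\tau/\sigma(t).
$$
Thus $a\in C^{0,\alpha}(\overline\Omega)$ whenever $\sigma(t)\le Ct^{1/\alpha}$. This gives the stated regularity for both choices of $\sigma$.

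*Two solutions.* We use the classical constructions, which rest on comparison and Keller's estimate [Ke]. Let $u$ be the increasing limit of the solutions $u_n$ with boundary value $n$. Let $U\ge u$ be the decreasing limit of large solutions $U_j$ in $\{d>1/j\}$. Both $u$ and $U$ are large solutions in $\Omega$.

Since $f$ is increasing, $w_1+M$ is a supersolution and $w_2-M$ is a subsolution for every $M\ge0$. Choose $M$ so that $w_2-M\le u\le w_1+M$ on $\{d=d_0\}$. Comparison in the collar gives $u_n\le w_1+M$ and $U_j\ge w_2-M$. Hence
$$
U-u\ge w_2-w_1-2M .
$$
The right side tends to infinity at $\partial\Omega$, because $\xi_2-\xi_1\to\pi$ and $\phi'\to\infty$. So $U\ne u$. ∎

## 6. Proof of Corollary D

*Part 1.* A solution satisfies $-\Delta z\le a$. It is therefore bounded by a multiple of the function $h$ associated with $\Delta$, and so it tends to zero at $\partial\Omega$. As in [A], put
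$$
H(s)=\int_1^sg,\qquad \psi(s)=\int_s^1e^{-H},\qquad u=\psi(z).
$$
Testing (1.1) with $e^{-H(z)}\chi$, for $\chi\in C_c^\infty(\Omega)$, gives
$$
\Delta u=a(x)f(u),\qquad f=e^{-H\circ\psi^{-1}} .
$$
The function $u$ is locally bounded, hence lies in $W^{2,N}_{\rm loc}$. It tends to $\psi(0+)$ at $\partial\Omega$. The function $f$ is nondecreasing because $g\ge0$.

If $\psi(0+)<\infty$, the maximum principle gives uniqueness. Otherwise, two solutions of (1.1) give two large solutions. Extend $f$ by a constant below the smaller of their minima, and apply Theorem A with $\mathcal L=a^{-1}\Delta$.

*Part 2.* Take $f,a,u,U$ from Section 5, with $\sigma=t^{1/\alpha}$ and $\alpha=2-2/\gamma$. The map $\zeta(s)=\int_s^\infty dt/f(t)$ is a decreasing diffeomorphism of $\mathbb R$ onto $(0,\infty)$. Define $g$ by $g(\zeta(s))=f'(s)$. Then $\zeta(u)$ and $\zeta(U)$ are distinct positive classical solutions of (1.1), continuous on $\overline\Omega$.

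By (5.1), as $s\to\infty$,
$$
\zeta(s)\asymp(\log s)^{-1/(\gamma-1)},\qquad f'(s)\asymp(\log s)^{\gamma/(\gamma-1)} .
$$
Thus $g(z)\asymp z^{-\gamma}$ near $0$.

Finally, test the equation with $(z-\varepsilon)^+$ and with $\min\{(z-\varepsilon)^+/\varepsilon,1\}$, and let $\varepsilon\to0$. This gives $z\in H_0^1(\Omega)$ and $\int_\Omega g(z)|\nabla z|^2\le\int_\Omega a$ for both solutions. ∎
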